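\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\usepackage{tikz-cd}
\usepackage[mathscr]{euscript}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\L}{\mathrm{L}}
\newcommand{\Ls}{\mathrm{L}^{\mathrm{s}}}
\newcommand{\Lq}{\mathrm{L}^{\mathrm{q}}}
\newcommand{\Ln}{\mathrm{L}^{\mathrm{n}}}
\newcommand{\Lvs}{\mathrm{L}^{\mathrm{vs}}}
\newcommand{\Lb}{\mathrm{L}^{\mathrm{b}}}
\newcommand{\lf}{\mathrm{lf}}
\newcommand{\tso}{\mathrm{tso}}
\newcommand{\ptso}{\overline{\mathrm{tso}}}
\newcommand{\ro}{\mathrm{ro}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\pcS}{\overline{\mathscr{S}}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
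\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator{\cofib}{cofib}
\renewcommand{\theenumi}{\roman{enumi}}

\swapnumbers
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{MainThm}{Main Theorem}
\newtheorem*{IntroCor}{Corollary}
\theoremstyle{definition}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Preliminaries}[Thm]{Preliminaries}
\newtheorem*{Construction}{Construction}

\title{Aspherical manifolds, boundaries and quasi-isometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a torsion-free hyperbolic group with boundary $S^4$ is the fundamental group of a closed aspherical $5$-manifold. This answers a question of Gromov in the one dimension above four not covered by Bartels, L\"uck and Weinberger. More generally, among Farrell--Jones groups with finite classifying space, the property of being the fundamental group of a closed aspherical $n$-manifold, $n\geq 5$, is determined by the quasi-isometry type, and also by the homeomorphism type of a $\cZ$-boundary. The proof compares the total surgery obstruction with its periodic variant, from which Hebestreit, Land, Weiss and Winges separate it by examples. It uses no homology manifolds.
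\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Wall asked whether every finitely presented Poincar\'e duality group is the fundamental group of a closed aspherical manifold. Gromov singled out the case of a torsion-free hyperbolic group $G$ whose boundary is a sphere $S^{n-1}$ \cite[p.~192]{Gromov}, and Bartels, L\"uck and Weinberger gave a positive answer in this case for $n\geq 6$ \cite{BLW}. They deduce from the Farrell--Jones conjecture that the periodic total surgery obstruction $\ptso(BG)$ vanishes, replace $BG$ by a homology manifold using \cite{BFMW}, and read off its resolution obstruction from the boundary. The middle step excludes $n=5$. It has since become delicate in the other dimensions too: the construction of \cite{BFMW} needs a euclidean reduction of the Spivak fibration \cite{erratum}, and Hebestreit, Land, Weiss and Winges found Poincar\'e complexes with $\ptso=0$ which have no such reduction \cite{HLWW}. \\

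In this note we settle the case $n=5$. We do so by an argument which works for all $n\geq 5$, bypasses homology manifolds, and applies to Farrell--Jones groups in general. \\

We compare two total surgery obstructions, which differ in the examples of \cite{HLWW}. Away from $2$ the normal L-theory of the integers vanishes, so the periodic obstruction loses sight of the fundamental class, and the copy of $\Z$ in $\pi_0\Lq(\Z)$ is free to absorb the obstruction to a euclidean reduction. For an aspherical complex whose group satisfies the Farrell--Jones conjecture, this copy of $\Z$ is all that separates $\ptso$ from Ranicki's total surgery obstruction $\tso$. We determine the corresponding integer by coarse geometry, so that the euclidean reduction becomes an output of the argument instead of an input. The integer has the following description.

\begin{Construction}
Let $X$ be a finite connected Poincar\'e complex of dimension $n$ with fundamental group $\pi$ and symmetric signature $\sigma(X)\in \Ls_n(\Z\pi)$. Consider closed smooth $n$-manifolds $N$ with a map $f\colon N\to X$ and an identification of the orientation system of $N$ with the pullback of that of $X$. We define $I(X)\subseteq\Q$ to be the set of all quotients $\deg(f)/k$, where $k$ is a positive integer and
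\[ f_*\sigma(N)=k\cdot\sigma(X)\quad\text{in }\Ls_n(\Z\pi)\otimes\Q. \]
We will see that $\ptso(X)$ is torsion if and only if $I(X)$ is non-empty, whereas $\tso(X)$ is torsion if and only if $1\in I(X)$. If $X$ is aspherical and $\pi$ is a Farrell--Jones group, then $I(X)$ turns out to consist of a single integer $i(X)$, the \emph{index} of $X$.
\end{Construction}

Here a \emph{Farrell--Jones group} is one which satisfies the K- and L-theoretic Farrell--Jones conjectures with coefficients in additive categories. We use $\cZ$-boundaries in the sense of Bestvina \cite{Bestvina}; the definition is recalled below.

\begin{MainThm}
Let $G$ be a Farrell--Jones group with a finite classifying space, and let $M$ be a closed aspherical topological manifold of dimension $n\geq 5$. Suppose that
\begin{enumerate}
\item $G$ and $\pi_1(M)$ admit homeomorphic $\cZ$-boundaries, or
\item $G$ and $\pi_1(M)$ are quasi-isometric.
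\end{enumerate}
Then $G$ is the fundamental group of a closed aspherical topological $n$-manifold.
\end{MainThm}

The group $\pi_1(M)$ is not required to be a Farrell--Jones group. Already the simplest choice of $M$, the torus, gives the answer to Gromov's question and to its analogue in non-positive curvature.

\begin{IntroCor}
Let $n\geq 5$ and let $G$ be a torsion-free group. Suppose that $G$ is hyperbolic with boundary $S^{n-1}$, or that it acts geometrically on a proper finite-dimensional $\mathrm{CAT}(0)$ space with visual boundary $S^{n-1}$. Then $G$ is the fundamental group of a closed topological manifold with universal cover $\R^n$.
\end{IntroCor}

The last section compares these results with earlier work and records what the argument gives in dimension four. There we also show that the index bounds the failure of a euclidean reduction for $BG$, and we use the construction of \cite{HLWW} to see that asphericity cannot be dropped.

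\section{Proof of the main result}

We first list the results that we take from the literature. Items (i)--(iv) concern surgery theory, where our notation is close to that of \cite{HLWW}. Items (v)--(ix) concern coarse geometry.

\begin{Preliminaries}\label{prelim}
\begin{enumerate}
\item\label{edge} Poincar\'e complexes are finite connected simplicial complexes, not necessarily orientable. L-groups, bordism and fundamental classes are twisted by the orientation character as in \cite[Appendix A]{Ranicki}, and we omit this from the notation. For a local system of spectra $R$ on $X$ we write $X\otimes R$ for its homotopy colimit. If $X$ is a Poincar\'e complex of dimension $n$, its homology with any local coefficients vanishes above degree $n$. Hence $\pi_n(X\otimes\tau_{\geq0}R)\to\pi_n(X\otimes R)$ is an isomorphism, and there is an \emph{edge homomorphism}
\[ \pi_n(X\otimes R)\longrightarrow H_n(X;\pi_0R), \]
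natural in $R$.

\item\label{FJ} Let $G$ be a torsion-free Farrell--Jones group. For every additive category with involution $\cA$ on which $G$ acts, the assembly map
\[ \L^{\langle-\infty\rangle}(\cA)_{hG}\longrightarrow \L^{\langle-\infty\rangle}(\cA\rtimes G) \]
is an equivalence. Moreover $\mathrm{Wh}(G)$, $\wt{K}_0(\Z G)$ and the negative K-groups of $\Z G$ vanish. Consequently $BG\otimes\Lq(\Z)\to\Lq(\Z G)$ is an equivalence for every decoration and orientation character. See \cite{BR,Lueck} for these statements. Hyperbolic groups are Farrell--Jones groups, and so are groups acting geometrically on proper finite-dimensional $\mathrm{CAT}(0)$ spaces, such as $\Z^n$ \cite{BLR,BL,Wegner}.

\item\label{tso} Let $X$ be a Poincar\'e complex of dimension $n$ with fundamental group $\pi$. Write $\Lvs(X)$ for its visible symmetric L-spectrum and $\Ln(\Z)$ for the normal L-spectrum of $\Z$. There is a cofibre sequence $\Lq(\Z\pi)\to\Lvs(X)\to X\otimes\Ln(\Z)$, and $\Ln(\Z)[\frac12]=0$. Put
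\[ \Ln_{1/2}(\Z)=H\Z\times_{H\Z/8}\tau_{\geq0}\Ln(\Z),\qquad \Lvs_{1/2}(X)=\Lvs(X)\times_{X\otimes\Ln(\Z)}\bigl(X\otimes\Ln_{1/2}(\Z)\bigr). \]
The visible signature of $X$ and its normal fundamental class, which lifts $[X]\in\pi_n(X\otimes H\Z)$, define an element of $\pi_n\Lvs_{1/2}(X)$. Its images in $\pi_n$ of
\begin{align*}
\cS(X)&=\cofib\bigl[X\otimes\tau_{\geq0}\Ls(\Z)\to\Lvs_{1/2}(X)\bigr]\simeq\cofib\bigl[X\otimes\tau_{\geq1}\Lq(\Z)\to\Lq(\Z\pi)\bigr],\\
\pcS(X)&=\cofib\bigl[X\otimes\Ls(\Z)\to\Lvs(X)\bigr]\simeq\cofib\bigl[X\otimes\Lq(\Z)\to\Lq(\Z\pi)\bigr]
\end{align*}
are $\tso(X)$ and $\ptso(X)$. If $X$ is homotopy equivalent to a closed topological manifold then $\tso(X)=0$, and the converse holds for $n\geq5$. See \cite{RanickiTSO}, \cite[Sections 15--17]{Ranicki} and \cite[2.1]{HLWW}.

\item\label{orientation} A closed smooth $n$-manifold $N$ has a class $[N]_\L\in\pi_n(N\otimes\tau_{\geq0}\Ls(\Z))$ which assembles to $\sigma(N)$ and is sent to $[N]$ by the edge homomorphism. It is induced by a map $\mathrm{MSO}\to\tau_{\geq0}\Ls(\Z)$ given by the signature in degrees divisible by four \cite[Section 16]{Ranicki}. This map is surjective on rational homotopy groups. Thus every element of $\pi_n(X\otimes\tau_{\geq0}\Ls(\Z))\otimes\Q$ has the form $\frac1k f_*[N]_\L$ with $k>0$ and $f\colon N\to X$.

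\item\label{bounded} Let $B$ be a metric space, where infinite distances are allowed. The objects of the additive category $\cC(B)$ are families $(V_b)_{b\in B}$ of finite-dimensional rational vector spaces, only finitely many of which are non-zero over any bounded set. Morphisms are matrices of bounded propagation, and transposition gives an involution. We put $\Lb(B)=\L^{\langle-\infty\rangle}(\cC(B))$; symmetric and quadratic L-theory agree here because $2$ is invertible.

A map is \emph{coarse} if it preserves uniformly bounded families of subsets and if preimages of bounded sets are finite unions of bounded sets. The spectrum $\Lb(B)$ is functorial for coarse maps. Simplicial complexes carry their path metric, in which distinct components are infinitely far apart.

\item\label{signature} Let $Y$ be a finite-dimensional locally finite simplicial complex with a coarse map $a\colon Y\to B$. Its rational chains form a complex in $\cC(B)$. If the cap product with a class $[Y]\in H_n^\lf(Y;\Z)$ is a chain equivalence in $\cC(B)$, the symmetric construction gives a \emph{bounded signature}
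\[ \sigma(Y,a)\in\Lb_n(B), \]
which is natural for coarse maps of $B$. This applies to a finely triangulated oriented PL manifold with a proper map to a locally finite simplicial complex $B$.

A homotopy equivalence $g\colon Y\to Y'$ is \emph{bounded over $B$} if it commutes with the maps to $B$ up to bounded error, and if it has an inverse and homotopies whose tracks have uniformly bounded images in $B$. If in addition $g_*[Y]=[Y']$, then $Y$ and $Y'$ have the same bounded signature. See \cite{RanickiLower}, \cite[Appendix C]{Ranicki} and \cite[Section 3]{FP}.

\item\label{transfer} Let $X$ be as in (\ref{tso}), and orient its universal cover $\wt X$. Rationalising and forgetting equivariance defines a homomorphism $\Ls_n(\Z\pi)\to\Lb_n(\wt X)$. By the definition of the signatures, it sends $\sigma(X)$ to $\sigma(\wt X,\id)$ and $f_*\sigma(N)$ to $\sigma(\wt N,\wt f)$. Here $\wt f\colon\wt N\to\wt X$ is the pullback of $f\colon N\to X$. It is a proper map of degree $\deg(f)$.

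\item\label{bordism} For a finite-dimensional locally finite simplicial complex $B$, let $\Omega^\lf(B)$ be the bordism spectrum of oriented, possibly non-compact, PL manifolds with a proper map to $B$. By transversality it is the locally finite $\mathrm{MSPL}$-homology of $B$. Applying the symmetric construction to manifold ads, as in \cite{Ranicki,LM} but with values in $\cC(B)$, refines the bounded signature to a map of spectra
\[ \Omega^\lf(B)\longrightarrow\Lb(B), \]
natural for inclusions of subcomplexes.

\item\label{Z} A \emph{$\cZ$-structure} on a group $G$ consists of a compact finite-dimensional absolute retract $\ol E$, a closed subset $Z$, and a free proper cocompact action of $G$ on $E=\ol E\setminus Z$. It is required that there be a homotopy $H_t\colon\ol E\to\ol E$ with $H_0=\id$ and $H_t(\ol E)\subseteq E$ for $t>0$. It is further required that, for every $\epsilon>0$, all but finitely many translates of any compact subset of $E$ have diameter less than $\epsilon$ in $\ol E$. One calls $Z$ a \emph{$\cZ$-boundary} of $G$.

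Without changing $Z$, one may take $E$ to be the universal cover of any finite model for $BG$. One has $\dim Z=\mathrm{cd}(G)-1$. The boundaries of torsion-free hyperbolic and $\mathrm{CAT}(0)$ groups appearing in the Corollary are $\cZ$-boundaries. See \cite[Section 1]{Bestvina} and \cite{BM}.
\end{enumerate}
\end{Preliminaries}

The first step is the comparison of the two total surgery obstructions.

\begin{Prop}\label{criterion}
Let $X$ be a Poincar\'e complex of dimension $n$.
\begin{enumerate}
\item The element $\ptso(X)$ is torsion if and only if $I(X)\neq\emptyset$. The element $\tso(X)$ is torsion if and only if $1\in I(X)$.
\item If $X$ is aspherical and $\pi_1(X)$ is a Farrell--Jones group, then $I(X)\neq\emptyset$, and $\tso(X)=0$ if and only if $1\in I(X)$.
\end{enumerate}
\end{Prop}

\begin{proof}
Write $\pi=\pi_1(X)$. As $\Ln(\Z)[\frac12]=0$, the definitions in \ref{prelim}(\ref{tso}) give
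\[ \pi_n\Lvs(X)\otimes\Q\cong\Ls_n(\Z\pi)\otimes\Q,\qquad \pi_n\Lvs_{1/2}(X)\otimes\Q\cong\bigl(\Ls_n(\Z\pi)\otimes\Q\bigr)\oplus H_n(X;\Q). \]
The elements determined by $X$ are $\sigma(X)$ and $(\sigma(X),[X])$. By \ref{prelim}(\ref{edge}), the maps defining $\pcS(X)$ and $\cS(X)$ have the same source on $\pi_n$. By \ref{prelim}(\ref{orientation}), their rational images consist of the elements
\[ \tfrac1k f_*\sigma(N)\qquad\text{and}\qquad \tfrac1k\bigl(f_*\sigma(N),\ \deg(f)\cdot[X]\bigr), \]
respectively. This proves (i).

In the situation of (ii), we have $\pcS(X)=0$ and $\cS(X)\simeq X\otimes\tau_{\leq0}\Lq(\Z)$ by \ref{prelim}(\ref{FJ}). Since $X$ has no homology above degree $n$, it follows that
\[ \pi_n\cS(X)\cong H_n(X;\pi_0\Lq(\Z))\cong\Z. \]
This group is torsion-free, so (ii) follows from (i).
\end{proof}

Next we show that the degree of a proper map can be recovered from its bounded signature. This is where the coefficients in the Farrell--Jones conjecture are needed.

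\begin{Prop}\label{degree}
Let $T$ be an aspherical Poincar\'e complex of dimension $n$ whose fundamental group $\Gamma$ is a Farrell--Jones group, and orient $\wt T$. There is a homomorphism
\[ d_T\colon\Lb_n(\wt T)\longrightarrow\Z \]
such that $d_T(\sigma(W,f))=\deg(f)$ for every oriented PL $n$-manifold $W$ without boundary and every proper map $f\colon W\to\wt T$.
\end{Prop}

\begin{proof}
Let $p\colon\wt T\to T$ be the projection and let $\tau$ run through the poset of closed simplices of $T$. Give $p^{-1}(\tau)$ its own path metric. By \ref{prelim}(\ref{bordism}) there is a commutative square
\[\begin{tikzcd}
\hocolim_\tau\Omega^\lf(p^{-1}(\tau)) \ar[r] \ar[d] & \Omega^\lf(\wt T) \ar[d] \\
\hocolim_\tau\Lb(p^{-1}(\tau)) \ar[r] & \Lb(\wt T).
\end{tikzcd}\]
Both diagrams on the left send inclusions of simplices to equivalences, so they are local systems of spectra on $T$. The upper map is an equivalence, because $T$ is finite and locally finite homology satisfies the Mayer--Vietoris property for subcomplexes.

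We claim that the lower map is an equivalence as well. Let $F$ be the fibre of $p$ over a base vertex, and let $\cA$ be the product, indexed by $F$, of copies of the category of finite-dimensional rational vector spaces. The space $p^{-1}(\tau)$ is a disjoint union of simplices at infinite distance from each other. Hence $\tau\mapsto\cC(p^{-1}(\tau))$ is the local system of categories with involution whose fibre is $\cA$, with $\Gamma$ permuting the factors through its monodromy action on $F$.

A morphism in $\cA\rtimes\Gamma$ is a matrix indexed by $F\times F$ which is supported on the graphs of finitely many monodromy transformations. A subset of $F\times F$ lies in finitely many such graphs precisely when the distance function of $\wt T$ is bounded on it. Since $F$ is coarsely dense in $\wt T$, this identifies $\cA\rtimes\Gamma$ with $\cC(\wt T)$. The lower map is therefore the assembly map for $\Gamma$ with coefficients in $\cA$, and the claim follows from \ref{prelim}(\ref{FJ}).

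Taking the signature in each factor gives a $\Gamma$-equivariant homomorphism $\L_0^{\langle-\infty\rangle}(\cA)\to\prod_F\Z$. We define $d_T$ as the composite
\[ \Lb_n(\wt T)\cong\pi_n\hocolim_\tau\Lb(p^{-1}(\tau))\longrightarrow H_n\bigl(T;\L_0^{\langle-\infty\rangle}(\cA)\bigr)\longrightarrow H_n\bigl(T;\textstyle\prod_F\Z\bigr)=H_n^\lf(\wt T;\Z)\cong\Z, \]
whose first arrow is the edge homomorphism.

Finally, $\pi_0\Omega^\lf(F)=\prod_F\Z$, and a positively oriented point has signature one. By naturality of the edge homomorphism, the composite of $d_T$ with the right vertical map of the square is thus the edge homomorphism
\[ \pi_n\Omega^\lf(\wt T)\longrightarrow H_n\bigl(T;\textstyle\prod_F\Z\bigr)=H_n^\lf(\wt T;\Z). \]
This homomorphism is induced by the Thom class $\mathrm{MSPL}\to H\Z$, so it sends $[W,f]$ to $f_*[W]$.
\end{proof}

\begin{Cor}\label{formula}
Let $T$ be as in Proposition~\ref{degree}, let $X$ be a Poincar\'e complex of dimension $n$, and let $a\colon\wt X\to\wt T$ be a continuous coarse map of degree one. Then every element of $I(X)$ is equal to $d_T(\sigma(\wt X,a))$.
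\end{Cor}

\begin{proof}
Suppose that $f_*\sigma(N)=k\cdot\sigma(X)$ rationally. Applying \ref{prelim}(\ref{transfer}) and pushing forward along $a$, we find
\[ \sigma(\wt N,a\wt f)=k\cdot\sigma(\wt X,a)\quad\text{in }\Lb_n(\wt T)\otimes\Q. \]
By Proposition~\ref{degree}, $d_T$ sends the left-hand side to $\deg(a\wt f)=\deg(f)$.
\end{proof}

Taking $T=X$ and $a=\id$, and using Proposition~\ref{criterion}(ii), we see that the index $i(X)$ of the introduction is a well-defined integer. We turn to the Main Theorem, beginning with the case that contains Gromov's question.

\begin{proof}[Proof of the Main Theorem]
Let $X$ be a finite simplicial model for $BG$, and let $Y$ be a finite simplicial complex homotopy equivalent to $M$. In each of the two cases we will produce the following data:
\begin{itemize}
\item a complex $T$ as in Proposition~\ref{degree};
\item continuous coarse maps $a\colon\wt X\to\wt T$ and $b\colon\wt Y\to\wt T$, where $b$ has degree $\pm1$;
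\item a homotopy equivalence $g\colon\wt X\to\wt Y$ which is bounded over $\wt T$.
\end{itemize}

Let us see why this suffices. The map $g$ is a proper homotopy equivalence, so $H^*(G;\Z G)=H^*_c(\wt X)$ is infinite cyclic and concentrated in degree $n$. Thus $X$ is a Poincar\'e complex of dimension $n$ \cite[Section VIII.10]{Brown}. Choose orientations so that $b$ and $g$ have degree one. The maps $a$ and $bg$ are a bounded distance apart and $\wt T$ is uniformly contractible, so they are properly homotopic and $a$ has degree one as well. Since $\tso(Y)=0$, Proposition~\ref{criterion}(i) gives $1\in I(Y)$. Corollary~\ref{formula} and the bounded homotopy invariance of \ref{prelim}(\ref{signature}) now yield
\[ i(X)=d_T(\sigma(\wt X,a))=d_T(\sigma(\wt Y,b))=1. \]
Hence $\tso(X)=0$ by Proposition~\ref{criterion}(ii). As $n\geq5$, the complex $X$ is homotopy equivalent to a closed topological $n$-manifold.

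\medskip

\emph{Case (i).} We take for $T$ the $n$-torus, so that $\wt T=\R^n$. By \ref{prelim}(\ref{Z}) there are $\cZ$-structures $\ol X=\wt X\cup Z$ and $\ol Y=\wt Y\cup Z$ with the same boundary $Z$.

We will use the following extension principle, in which $\ol E$ is one of $\ol X$, $\ol Y$ and the disc $D^n$, and $E$ is the complement of its boundary. If $K_0$ is a non-empty closed subset of a compact metric space $K$, then every map $K_0\to\ol E$ has an extension to $K$ which sends $K\setminus K_0$ into $E$. Indeed, some extension $\varphi$ exists because $\ol E$ is an absolute retract, and we may replace it by
\[ x\longmapsto H_{\min\{1,\mathrm{dist}(x,K_0)\}}(\varphi(x)). \]

The identity of $Z$ therefore extends to maps $g\colon\ol X\to\ol Y$ and $h\colon\ol Y\to\ol X$ with $g(\wt X)\subseteq\wt Y$ and $h(\wt Y)\subseteq\wt X$. Apply the principle again with $K=\ol X\times[0,1]$ and $K_0=Z\times[0,1]\cup\ol X\times\{0,1\}$, and likewise for $\ol Y$. This gives homotopies $hg\simeq\id$ and $gh\simeq\id$ which are stationary on $Z$ and preserve its complement.

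We have $\check H^{n-1}(Z;\Z)\cong H^n_c(\wt Y;\Z)\cong\Z$ and $\dim Z=n-1$. By Hopf's theorem there is a map $Z\to S^{n-1}$ inducing an isomorphism on $\check H^{n-1}$. Extend it to a map $\beta\colon\ol Y\to D^n$ which sends $\wt Y$ into the open disc. The restriction of $\beta$ to $\wt Y$ is then a proper map to the open disc, and it has degree $\pm1$.

It remains to identify the open disc with $\R^n$ in such a way that everything becomes bounded. Let $\cU$ be the family of subsets of the open disc consisting of
\begin{itemize}
\item the images under $\beta g$ of the simplices of $\wt X$ and of the tracks of $hg\simeq\id$ in $\wt X$, and
\item the images under $\beta$ of the simplices of $\wt Y$ and of the tracks of $gh\simeq\id$ in $\wt Y$.
\end{itemize}
For every $\epsilon>0$, the members of $\cU$ of diameter at least $\epsilon$ lie in a common compact subset of the open disc. For images of simplices, this holds because there are only finitely many such members, by uniform continuity and the definition of a $\cZ$-structure. For tracks, uniform continuity shows that those starting sufficiently near $Z$ have small image. The remaining tracks start in a compact subset of $\wt X$ or $\wt Y$, and so stay in a compact subset.

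It follows that the members of $\cU$ meeting a given compact subset of the open disc also lie in a common compact subset of it. We can thus choose radii $0=r_0<r_1<r_2<\cdots$ converging to $1$, with $r_1\geq\frac12$, such that for all $k\geq1$:
\begin{itemize}
\item every member of diameter at least $1/k$ lies in the open ball of radius $r_k$, and
\item every member meeting the ball of radius $r_k$ lies in the ball of radius $r_{k+1}$.
\end{itemize}
Let $\lambda\colon[0,1)\to[0,\infty)$ be a homeomorphism with $\lambda(r_k)=k$, and let $\rho(x)=\lambda(|x|)\,x/|x|$ be the resulting radial homeomorphism from the open disc to $\R^n$.

Given $U\in\cU$, let $k\geq0$ be maximal such that $U$ misses the open ball of radius $r_k$. Then $U$ lies in the ball of radius $r_{k+2}$, so the points of $\rho(U)$ have norm between $k$ and $k+2$. If $k=0$, then $\rho(U)$ has diameter at most $4$. If $k\geq1$, then $U$ has diameter less than $1/k$ and its points have norm at least $\frac12$, so their directions $x/|x|$ differ by at most $4/k$. In this case
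\[ \mathrm{diam}\,\rho(U)\leq 2+(k+2)\cdot\frac4k\leq14. \]
Therefore $a=\rho\beta g$ and $b=\rho\beta$ are proper maps sending simplices to uniformly bounded sets, and so they are coarse. The same bound applied to the tracks shows that $g$ is a homotopy equivalence bounded over $\R^n$.

\medskip

\emph{Case (ii).} The complexes $\wt X$ and $\wt Y$ are quasi-isometric. They are finite-dimensional, and they are uniformly contractible because they are contractible and carry cocompact simplicial group actions. By induction over skeleta, a quasi-isometry and a quasi-inverse can be replaced, within bounded distance, by continuous maps $g\colon\wt X\to\wt Y$ and $b\colon\wt Y\to\wt X$. The same induction on $\wt X\times[0,1]$ and $\wt Y\times[0,1]$ gives homotopies $bg\simeq\id$ and $gb\simeq\id$ with uniformly bounded tracks. In particular $g$ is a proper homotopy equivalence, so $X$ is a Poincar\'e complex of dimension $n$ as above. We may now take $T=X$ and $a=\id$.
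\end{proof}

\begin{proof}[Proof of the Corollary]
By \ref{prelim}(\ref{FJ}) and (\ref{Z}), $G$ is a Farrell--Jones group with $\cZ$-boundary $S^{n-1}$. It has a finite classifying space, since the compact ANR $E/G$ has the homotopy type of a finite complex. As $S^{n-1}$ is also a $\cZ$-boundary of $\Z^n$, the Main Theorem provides a closed aspherical $n$-manifold with fundamental group $G$. By the proof of case (i), its universal cover is properly homotopy equivalent to $\R^n$, and hence simply connected at infinity. Being contractible, it has a PL structure \cite{KS}, so it is homeomorphic to $\R^n$ by \cite{Stallings}.
\end{proof}

\begin{Rmk}\label{invariance}
The manifold $M$ entered only through the Poincar\'e complex $Y$ and the fact that $1\in I(Y)$. The same proof therefore shows that two aspherical Poincar\'e complexes with Farrell--Jones fundamental groups have the same index whenever these groups are quasi-isometric or have homeomorphic $\cZ$-boundaries.
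\end{Rmk}

\section{Consequences and addenda}

We close by placing the argument among earlier results and noting what else it yields.

\subsubsection*{Relation to the literature}
\begin{enumerate}
\item The closest earlier work is \cite{BLW}. For hyperbolic groups and $n\geq6$, the Corollary is part of Theorem A there. That paper also treats the dependence on the boundary and on the quasi-isometry type when both groups are hyperbolic and $n\geq6$, and the idea of computing the obstruction at the boundary is due to its authors. In that range we contribute only a proof that is independent of \cite{BFMW} and of \cite[Theorem 16.6]{FP}, the two statements which \cite{HLWW} shows to be incompatible. To our knowledge the case $n=5$ is new, as is the Main Theorem for general Farrell--Jones groups.

\item Ferry, L\"uck and Weinberger used $\cZ$-boundaries and homology manifolds to prove a stable form of Cannon's conjecture, which concerns $n=3$ \cite{FLW}. In that dimension a degree one normal map is available from the start.

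\item The index is the homotopy-theoretic counterpart of Quinn's index of a homology manifold, and its description by assembly goes back to \cite[Section 25]{Ranicki} and \cite{BFMW}. The device in Proposition~\ref{degree} of viewing a coarse assembly map as an assembly map with coefficients is borrowed from Yu's work on the Baum--Connes conjecture \cite{Yu}. Passing from control at a boundary to bounded control over $\R^n$ is a familiar step in proofs of the Novikov conjecture, compare \cite{CP}.

\item We do not know whether the index is always $1$. By Proposition~\ref{criterion}, this is Wall's question for Farrell--Jones groups in dimensions $n\geq5$. Remark~\ref{invariance} shows that the answer for a given group depends only on its large-scale geometry.

\item Gromov's question for $n=3$ and $n=4$ is not settled here. In dimension four, a counterexample to Wall's question has recently been given in \cite{OpenAI}.
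\end{enumerate}

\subsubsection*{Dimension four}
The hypothesis $n\geq5$ was needed only to pass from $\tso(X)=0$ to a manifold.

\begin{Prop}
Let $G$ and $M$ be as in the Main Theorem, but with $n=4$. Then $G\times\Z$ is the fundamental group of a closed aspherical topological $5$-manifold. In particular, this holds for every torsion-free hyperbolic group $G$ with boundary $S^3$.
\end{Prop}

\begin{proof}
The proof of the Main Theorem gives $\tso(X)=0$ for $X=BG$. Hence there is a degree one normal map from a closed topological manifold to $X$ with vanishing surgery obstruction \cite[Section 17]{Ranicki}. Its product with $S^1$ is a five-dimensional normal map with vanishing surgery obstruction, and so is normally bordant to a homotopy equivalence.
\end{proof}

\subsubsection*{Uniformly contractible manifolds}
In case (ii) of the Main Theorem, the space with which $G$ is compared need not carry any group action.

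\begin{Prop}
Let $G$ be a Farrell--Jones group with a finite classifying space. If $G$ is quasi-isometric to a complete, uniformly contractible Riemannian manifold $W$ of dimension $n\geq5$, then $G$ is the fundamental group of a closed aspherical topological $n$-manifold.
\end{Prop}

\begin{proof}
Let $X$ be a finite model for $BG$, and triangulate $W$ with simplices of diameter at most $1$. As in case (ii), there is a homotopy equivalence $b\colon W\to\wt X$ which is bounded over $\wt X$, and $X$ is a Poincar\'e complex of dimension $n$. Orient $W$ so that $b$ has degree one. Then
\[ i(X)=d_X(\sigma(\wt X,\id))=d_X(\sigma(W,b))=1 \]
by Corollary~\ref{formula} and Proposition~\ref{degree}. Thus $\tso(X)=0$.
\end{proof}

\subsubsection*{Euclidean reductions}
For an oriented Poincar\'e complex $X$ of dimension $n$, let $\ro(X)\in\pi_{n-1}(X\otimes\tau_{\geq1}\Lq(\Z))$ be the obstruction to a euclidean reduction of the Spivak fibration, as in \cite[2.1(ix)]{HLWW}. The phenomenon discovered there can occur for the classifying space of a Farrell--Jones group only at primes dividing the index.

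\begin{Prop}
Let $X$ be an oriented aspherical Poincar\'e complex whose fundamental group is a Farrell--Jones group. Then $i(X)\cdot\ro(X)=0$.
\end{Prop}

\begin{proof}
Since $\ptso(X)=0$, the element $\ro(X)$ vanishes $2$-locally by the proof of \cite[Proposition 3.1]{HLWW}. For the same reason there is a class $u\in\pi_n(X\otimes\tau_{\geq0}\Ls(\Z))$ which assembles to the visible signature of $X$. By \ref{prelim}(\ref{orientation}) and the definition of the index, its image under the edge homomorphism is $i(X)\cdot[X]$. After inverting $2$, the element $\ro(X)$ is, up to sign, the image of $[X]$ under the second map in the exact sequence
\[ \pi_n(X\otimes\tau_{\geq0}\Ls(\Z))[\tfrac12]\longrightarrow H_n(X;\Z[\tfrac12])\longrightarrow\pi_{n-1}(X\otimes\tau_{\geq1}\Lq(\Z))[\tfrac12], \]
see \cite[2.1(ix)]{HLWW}. So $i(X)\cdot\ro(X)$ also vanishes after inverting $2$, and is therefore zero.
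\end{proof}

One might hope that a bounded homotopy equivalence from $\wt X$ to the universal cover of a closed manifold gives a euclidean reduction for formal reasons. It does not, even if the fundamental groups agree.

\begin{Ex}
For an oriented spherical fibration $\xi$ with mod $3$ Thom class $U$, define a cohomology class $e(\xi)$ of degree five by $Q_1U=e(\xi)U$, where $Q_1$ is the Milnor primitive. This class is additive in $\xi$, and it vanishes on euclidean bundles by \cite[Theorem 4-1]{Tsuchiya} and \cite{KS}.

Following \cite{HLWW}, let $x$ be the stable spherical fibration over the Moore space $M(\Z/3,4)$ given by an element of order three in the third stable stem. This element is detected by $P^1$, so $e(x)\neq0$. Take a closed oriented smooth manifold with a map to $M(\Z/3,4)$ inducing an isomorphism on $H_4$, as constructed there. Hyperbolisation provides a closed aspherical manifold $N$ mapping to it with degree one \cite{DJ}. The pullback $\xi$ of $x$ to $N$ still has $e(\xi)\neq0$.

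Represent $\xi$ by an $S^k$-fibration $E\to N$ with a section, where $k\geq3$. The Spivak fibration of the Poincar\'e complex $E$ is the pullback of $\nu_N-\xi$. Its class $e$ is non-zero, so it has no euclidean reduction. On the other hand, $\wt N$ is contractible, so $\wt E\to\wt N$ is fibre homotopically trivial. Thus $\wt E$ is boundedly homotopy equivalent to the universal cover of the closed manifold $N\times S^k$.
\end{Ex}

\end{document}
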